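\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}

\title[Analytic Langlands correspondence for $\mathbf{PGL}_n$]{On the analytic Langlands correspondence for $\mathbf{PGL}_n$ over a complex curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ov}[1]{\overline{#1}}
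\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be a compact Riemann surface of genus $g\geq 2$ and let $\cB$ be the stack of $\PGL_n$-bundles on $X$. Etingof, Frenkel and Kazhdan have conjectured that the spectrum of the Hecke operators on square-integrable half-densities on $\cB$ consists of all the $\SL_n$-opers whose monodromy is fixed by complex conjugation. We let the Hecke operators act on distributions on the whole stack and show that an eigendistribution with non-zero eigenvalue is automatically square-integrable. We then turn the Galois invariance of the monodromy of an oper into such an eigendistribution. It follows that every real oper occurs in the spectrum, for all $n$. Together with the opposite inclusion, due to Etingof, Frenkel and Kazhdan, this establishes the analytic Langlands correspondence for $\PGL_n$ in genus $g\geq 3$.
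\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background on Hecke operators}\label{background}

We fix an integer $n\geq 2$ and a compact connected Riemann surface $X$ of genus $g\geq 2$, with canonical bundle $K$. Let $\cB$ be the stack of $\PGL_n$-bundles on $X$. Its points are vector bundles of rank $n$ taken up to twisting by line bundles, and its $n$ connected components are indexed by the degree modulo $n$. The stable $\PGL_n$-bundles with trivial automorphism group form a smooth variety $\cB^\circ$, which is open and dense in $\cB$. The canonical bundle $\omega$ of $\cB$ has fibers $\omega_E=\det R\Gamma(X,\ad\,E)$.

For a holomorphic line bundle $L$, we write $|L|$ for the smooth line bundle whose transition functions are the absolute values of those of $L$. Thus sections of $|K_Y|^2$ are densities on a complex manifold $Y$, and sections of $|\omega|$ are half-densities on $\cB$. We set $\cH:=L^2(\cB^\circ,|\omega|)$.

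Given $x\in X$ and $0<k<n$, the subsheaves $E'\subset E$ with $E/E'\simeq\C_x^{\,k}$ form a Grassmannian $\mathrm{Gr}$. There is a canonical isomorphism
\begin{equation}\label{hecke_iso}
\omega_{E'}\simeq\omega_E\otimes K_{\mathrm{Gr}}^{2}\otimes K_x^{-k(n-k)}
\end{equation}
(\cite{BD}, \cite[Theorem 1.1]{EFK2}). Once a coordinate at $x$ is chosen, a half-density $f$ therefore restricts to a density on $\mathrm{Gr}$, and the Hecke operator is
$$\big(H_k(x)f\big)(E):=\int_{E'\in\mathrm{Gr}}f(E').$$
This makes sense almost everywhere for any measurable $f\geq 0$. These integral operators commute with one another, $H_{n-k}(x)$ is the transpose of $H_k(x)$, and the Hecke operator attached to any non-zero dominant coweight is a product of them (\cite{BK1}, \cite[\S1.2]{EFK2}).

\subsection{Real opers}

Fix a square root of $K$. An $\SL_n$-oper is a holomorphic differential operator $K^{(1-n)/2}\lra K^{(1+n)/2}$ which is locally of the form $\partial^n+q_2\partial^{n-2}+\dots+q_n$. Opers form an affine space $\Op$. The local system $V_\chi$ of an oper $\chi$ is irreducible (\cite[Proposition 4.8]{Wentworth}), and there is a dual oper $\chi^*$ with $V_{\chi^*}\simeq V_\chi^*$. The group $\mathrm{Gal}(\C/\R)$ acts on local systems by complex conjugation.

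\begin{definition}
An oper $\chi$ is called real if $\ov{V_\chi}\simeq V_\chi$. The set of real opers is denoted by $\Op_\R$.
\end{definition}

\noindent For example, the $(n-1)$-st symmetric power of the uniformizing $\SL_2$-oper is real. For a real oper, pairing the local solutions with their conjugates gives a single-valued section $\Phi_\chi$ of $|K|^{1-n}$, defined up to a scalar.

Beilinson and Drinfeld identify the algebra $D$ of polynomial functions on $\Op$ with the algebra of global differential operators on $\omega^{1/2}$, on each component of $\cB$ (\cite{BD}). Since $|\omega|=\omega^{1/2}\otimes\ov{\omega}{}^{1/2}$, both $D$ and $\ov{D}$ act on half-densities. The quantum Hitchin equations of $\chi$ are
\begin{equation}\label{hitchin}
P\psi=\chi(P)\,\psi\quad\text{and}\quad\ov{P}\psi=\ov{\chi^*(P)}\,\psi\qquad\text{for all }P\in D.
\end{equation}

\subsection{The analytic Langlands correspondence}

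\subsubsection{Position of the problem}
Following a proposal of Teschner for $\SL_2$ (\cite{Teschner}), Etingof, Frenkel and Kazhdan conjectured that the Hecke operators are compact on $\cH$ and that the spectrum is exactly $\Op_\R$ (\cite[Conjectures 1.2 and 1.11(2)]{EFK2}; see also \cite{EFK1}). For $\PGL_n$, they reduced one inclusion to the compactness statement.

\begin{theorem}[{\cite[\S\S1.3--1.4]{EFK2}}]\label{EFK}
Let $g\geq 3$. Assume that the Hecke operators extend to commuting compact normal operators on $\cH$ with trivial common kernel. Then there is a subset $\mathcal{S}\subset\Op_\R$ and an orthogonal decomposition $\cH=\widehat{\bigoplus}_{\chi\in\mathcal{S}}\cH_\chi$ with the following properties.
\begin{enumerate}
\item The space $\cH_\chi$ has dimension $n$ and its elements solve \eqref{hitchin} on $\cB^\circ$.
\item Every joint eigenvector of the Hecke operators lies in some $\cH_\chi$.
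\item The eigenvalues of $x\mapsto H_1(x)$ on $\cH_\chi$ are multiples of $\Phi_\chi$.
\end{enumerate}
\end{theorem}

\noindent We quote this for $g\geq3$ because \cite{EFK2} assumes that all the relevant modifications of a general bundle lie in $\cB^\circ$. For $k=1$ and $k=n-1$, a dimension count gives this when $g\geq 3$, but it can fail when $g=2$.

The remaining problem is to show that $\mathcal{S}=\Op_\R$, and it is a problem of existence. A real oper yields a solution of \eqref{hitchin} on the locus of very stable bundles, but this solution is singular along the boundary of that locus. One has to prove that it is square-integrable and that it is an eigenvector of the Hecke operators. This was done in \cite{EFK1,EFK3} for $\PGL_2$ on $\mathbb{P}^1$ with four or five marked points. In higher genus, $\Op_\R$ is known to be discrete, by Faltings for $n=2$ (\cite{Faltings}) and by Dimakis and Wentworth in general (\cite{DW}). We know of no earlier result on the equality $\mathcal{S}=\Op_\R$ for $n\geq 3$.

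\subsubsection{Statement of the correspondence}
Let $\cD'$ be the space of distributional half-densities on the whole stack $\cB$, unstable points included (Definition \ref{def_dist}). Let $\cE_\chi\subset\cD'$ be the space of solutions of \eqref{hitchin}.

\begin{theorem}[Every real oper occurs]\label{main}
Let $g\geq 2$, $n\geq 2$ and $\chi\in\Op_\R$. Then $\cE_\chi$ is the direct sum of $n$ lines, one on each component of $\cB$. It is contained in $\cH$, and it has a basis of joint eigenvectors of the Hecke operators.
\end{theorem}

The analytic input is the following result. Its last part verifies the hypothesis of Theorem \ref{EFK}.

\begin{theorem}\label{analytic}
Let $g\geq 2$ and $n\geq 2$. The space $\cH$ embeds in $\cD'$, the Hecke operators act on $\cD'$, and the following hold.
\begin{enumerate}
\item No non-zero element of $\cD'$ is killed by all the operators $H_1(x)$, $x\in X$.
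\item If $\psi\in\cD'$ and $H_k(x)\psi=\beta\psi$ for some $k$, some $x$ and some $\beta\neq0$, then $\psi\in\cH$.
\item The $H_k(x)$ are commuting compact normal operators on $\cH$.
\end{enumerate}
\end{theorem}

\begin{corollary}[The analytic Langlands correspondence for $\PGL_n$]\label{ALC}
If $g\geq 3$, there is an orthogonal decomposition
$$L^2(\cB^\circ,|\omega|)=\widehat{\bigoplus_{\chi\in\Op_\R}}\cE_\chi$$
in which $\dim\cE_\chi=n$ and the eigenvalues of $H_1$ on $\cE_\chi$ are multiples of $\Phi_\chi$.
\end{corollary}

One step of the proof follows Schaffhauser's Narasimhan-Seshadri correspondence for Real and Quaternionic bundles (\cite{Sch}). It is to control a complex gauge orbit through the Yang-Mills point in its closure, compactness being supplied by unitary representations. In Section \ref{stack}, this and a contraction argument reduce all estimates on $\cB$ to one compact set. In \cite{Sch}, a Galois-invariant simple object carries a semilinear structure, unique up to a scalar, whether its type is Real or Quaternionic. In Section \ref{galois}, we obtain a similar structure on a Hecke eigensheaf, and this structure is the eigendistribution. In between, Section \ref{hecke} shows that eigendistributions are functions.

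Several other ideas are borrowed. Hecke operators on the stack itself are studied by Braverman and Kazhdan (\cite{BK2}), and the contraction of very unstable strata is used for $D$-modules by Drinfeld and Gaitsgory (\cite{DG}). The estimate \eqref{LY} is of the kind introduced in ergodic theory by Doeblin-Fortet and Lasota-Yorke. The construction of solutions from the monodromy of the eigensheaf, on the very stable locus, is in \cite{Teschner,EFK1}. The deep results that we quote, among them the geometric Langlands theorem, are listed in Section \ref{sheaves}.

\section{Distributions on the stack of bundles}\label{stack}

\subsection{Charts and transfers}

A \emph{chart} is a complex manifold $Y$ with a submersion to $\cB$, that is, a holomorphic family $(E_y)_{y\in Y}$ whose Kodaira-Spencer map is everywhere onto. The variety $\cB^\circ$ is a chart, and its preimage in any chart has full measure. For two charts, $Y\times_\cB Y'$ is the manifold of triples $(y,y',E_y\simeq E_{y'})$. Both of its projections are submersions.

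\begin{definition}\label{def_dist}
An element $\psi$ of $\cD'$ is a family of generalized sections $\psi_Y$ of $|\omega|$, one on each chart, compatible with pullback by submersions over $\cB$. We denote by $\cL\subset\cD'$ the subspace of those $\psi$ for which every $\psi_Y$ is locally integrable.
\end{definition}

\noindent Equivalently, $\cL$ consists of the measurable half-densities on $\cB^\circ$ whose pullback to every chart is locally integrable.

A \emph{test section} on $Y$ is a smooth compactly supported section $\phi$ of $|\omega|^{-1}\otimes|K_Y|^2$. We write $\psi(\phi)=\int_Y\phi\,\psi_Y$ for $\psi\in\cD'$. We use the same notation, with values in $[0,\infty]$, when $\phi\geq0$ and $\psi$ is a non-negative measurable half-density. Both kinds of $\psi$ will be called \emph{admissible}. On each chart we fix positive trivializations of $|\omega|$ and $|K_Y|^2$, as well as $C^l$ norms $\|\cdot\|_l$ on compact sets.

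Let $b$ and $a$ be the projections from $Y\times_\cB Y'$ to $Y$ and $Y'$. Let $\rho\geq0$ be a smooth compactly supported density along the fibers of $b$. The \emph{elementary operator}
$$S_\rho\phi:=a_*(\rho\cdot b^*\phi)$$
is positive, is bounded for each $C^l$ norm, and satisfies $\psi(S_\rho\phi)=\psi((b_*\rho)\phi)$. A composite of elementary operators is elementary, as one sees by integrating over the middle chart.

\begin{definition}
Let $C\subset Y$ and $C'\subset Y'$ be compact. A \emph{transfer} from $C$ to $C'$ is a finite or infinite sum $S=\sum_jS_{\rho_j}$ such that:
\begin{enumerate}
\item all the $\rho_j$ are supported above one compact subset of $Y\times C'$;
\item $\sum_j\|S_{\rho_j}\|_{C^l\to C^l}<\infty$ for every $l\geq0$;
\item $\psi(S\phi)=\psi(\phi)$ for all admissible $\psi$ and all $\phi$ supported in $C$.
\end{enumerate}
\end{definition}

\noindent Transfers can be composed, and they can be glued with a partition of unity. The transpose of a transfer maps $L^1(C')$ boundedly to $L^1(C)$. Choosing $\rho$ with $b_*\rho=1$ near $y$, we obtain the following fact.
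\begin{equation}\label{local}
\parbox{0.85\textwidth}{If $E_y\simeq E_{y'}$, then every compact neighborhood of $y'$ receives a transfer from some compact neighborhood of $y$.}
\end{equation}

\subsection{Orbit closures and reduction to a compact set}

\begin{proposition}\label{reduction}
There is a chart $Y_0$ and a compact set $C_0\subset Y_0$, a finite disjoint union of closed balls, such that every compact subset of every chart admits a transfer to $C_0$. Every stable bundle is represented in the interior of $C_0$.
\end{proposition}

\begin{proof}
We normalize degrees to lie in $\{0,\dots,n-1\}$. Call a bundle \emph{deep} if two consecutive slopes of its Harder-Narasimhan filtration differ by more than $2g-2$. The other bundles have finitely many Harder-Narasimhan types.

\emph{Bundles that are not deep.} The image of an open subset of a chart is open in the space of complex gauge orbits. The closure of the orbit of $E$ contains the direct sum $\mathrm{gr}\,E$ of the stable factors of its Harder-Narasimhan quotients (\cite{AB}). So an open set which contains $\mathrm{gr}\,E$ contains $E$. By the Narasimhan-Seshadri theorem (\cite{NS}), the bundles $\mathrm{gr}\,E$ of a given type are the continuous image of a compact space of unitary representations. Hence finitely many relatively compact balls in charts represent all the bundles that are not deep. Let $C_0$ be the disjoint union of their closures.

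Call $E$ \emph{good} if some point above $E$, in some chart, has a neighborhood with a transfer to $C_0$. By \eqref{local}, this then holds for every point above $E$. It suffices to prove that all bundles are good, and we know this for those that are not deep. We argue by induction on the Harder-Narasimhan polygon, there being finitely many polygons below a given one.

\emph{A chart at a deep bundle.} Let $E$ be deep. Its filtration has a term $E_1$, with quotient $E_2$, such that
\begin{equation}\label{gap}
\mu_{\min}(E_1)-\mu_{\max}(E_2)>2g-2.
\end{equation}
Then $\Hom(E_1,E_2)=0$ and, by Serre duality, $\Ext^1(E_2,E_1)=0$. In particular $E\simeq E_1\oplus E_2$. Let $r_i$ and $d_i$ be the rank and degree of $E_i$, and put $\alpha=r_2d_1-r_1d_2$.

Take a small polydisc $Z$ parametrizing a versal deformation $(E_{1,z},E_{2,z})$ of the pair, so that \eqref{gap} holds on $Z$. The spaces $\Ext^1(E_{1,z},E_{2,z})$ form a trivial bundle $Z\times\C^m$. By the Riemann-Roch theorem,
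\begin{equation}\label{RR}
m=\alpha+r_1r_2(g-1)>\alpha.
\end{equation}
Let $0\to E_{2,z}\to E_{z,e}\to E_{1,z}\to0$ be the universal extension. Multiplication by $t\in\C^*$ on $E_{2,z}$ induces isomorphisms $E_{z,e}\simeq E_{z,te}$. The Kodaira-Spencer map is onto along $e=0$, hence everywhere by this $\C^*$-action. So $Z\times\C^m$ is a chart.

On this chart, $\omega$ is pulled back from $Z$, because determinants are multiplicative in exact sequences. The group $\C^*$ acts on it with weight
$$\chi(E_1^*\otimes E_2)-\chi(E_2^*\otimes E_1)=-2\alpha,$$
where $\chi$ is here the Euler characteristic. In a trivialization pulled back from $Z$, every admissible $\psi$ therefore satisfies
\begin{equation}\label{homog}
\psi(z,te)=|t|^{-2\alpha}\psi(z,e).
\end{equation}

We claim that $E_{z,e}$ is good when $e\neq0$. By semi-continuity, its polygon lies on or below that of $E$. Suppose that the two are equal. Then $E_{z,e}$ has a subbundle $F$ of rank $r_1$ and degree $d_1$. If $s$ is the rank of $F\cap E_{2,z}$, then
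$$d_1=\deg F\leq d_1-s\,\mu_{\min}(E_{1,z})+s\,\mu_{\max}(E_{2,z}).$$
Thus $s=0$ and $F$ maps isomorphically onto $E_{1,z}$, which forces $e=0$. The claim now follows from the induction hypothesis.

\emph{Contraction.} Let $\xi(e)$ be a smooth non-increasing function of $|e|$, equal to $1$ for $|e|\leq1$ and to $0$ for $|e|\geq2$, and put $\eta(e)=\xi(e)-\xi(2e)$. Let $\zeta\geq0$ be a cut-off function on $Z$ equal to $1$ near $0$. If $\phi$ is supported in $\{\zeta=1,\ |e|\leq1\}$, then
$$\phi=\sum_{0\leq j<J}\eta(2^je)\,\phi+\xi(2^Je)\,\phi.$$
Put $\phi_j(z,e)=\phi(z,2^{-j}e)$. By \eqref{homog},
$$\psi(\phi)=\sum_{0\leq j<J}4^{-j(m-\alpha)}\psi(\zeta\eta\,\phi_j)+4^{-J(m-\alpha)}\psi(\zeta\xi\,\phi_J).$$
The $C^l$ norms of $\zeta\eta\phi_j$ and $\zeta\xi\phi_j$ are $O(\|\phi\|_l)$, uniformly in $j$. By \eqref{RR}, we can let $J\to\infty$ when $\psi\in\cD'$, and we get
$$\psi(\phi)=\sum_{j\geq0}4^{-j(m-\alpha)}\psi(\zeta\eta\,\phi_j).$$
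The same formula holds for measurable $\psi\geq0$, by monotone convergence.

The support of $\zeta\eta$ lies above good bundles, so it admits a transfer $S'$ to $C_0$. Dilations are automorphisms of the chart over $\cB$, so $\phi\mapsto S'(\zeta\eta\phi_j)$ is a sum of elementary operators. Therefore $\phi\mapsto\sum_j4^{-j(m-\alpha)}S'(\zeta\eta\phi_j)$ is a transfer, and $E$ is good.
\end{proof}

Define a measurable half-density $w$ on $\cB^\circ$, with values in $[0,\infty]$, by
\begin{equation}\label{def_w}
\int_{\cB^\circ}wf=\int_{C_0}f_{Y_0}\quad\text{for all measurable }f\geq0.
\end{equation}
Proposition \ref{reduction} shows that $w>0$ almost everywhere and that
$$\cL=\Big\{f\ :\ \int w|f|<\infty\Big\}.$$
Thus $\cL$ is a closed subspace of $L^1(C_0)$. We do not yet know that $w$ is finite anywhere. This will be proved in Lemma \ref{w_finite}.

\section{Hecke operators on distributions}\label{hecke}

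\subsection{Chains of modifications}

Fix $x$ and $k$ and write $A=H_k(x)$. Let $P^d_k(E)$ be the variety of chains $E=E_0\supset E_1\supset\dots\supset E_d$ with $E_{i-1}/E_i\simeq\C_x^{\,k}$. It is an iterated Grassmann bundle, hence smooth, projective and connected. Up to twisting, the variety of such chains \emph{ending} at $E$ is $P^d_{n-k}(E)$.

For a chart $Y$, the varieties $P^d_k(E_y)$ are the fibers of a proper submersion $b:W\lra Y$, and the family of the $E_d$ makes $W$ a chart. By \eqref{hecke_iso}, $b^*$ takes test sections to test sections. The formula
\begin{equation}\label{def_A}
(A^d\psi)(\phi)=\psi(b^*\phi)
\end{equation}
holds for measurable $\psi\geq0$, and it defines the action of the Hecke operators on $\cD'$. Operators at distinct points commute on $\cD'$, by Fubini's theorem.

Take $\phi\geq1$ on $C_0$ in \eqref{def_A} and transfer $b^*\phi$ to $C_0$. This gives $\int w\,Af\leq c\int wf$ for all $f\geq0$. So the Hecke operators are bounded on $\cL$ and, by transposition,
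\begin{equation}\label{schur}
H_k(x)\,w\leq c\,w\quad\text{almost everywhere, for all }k.
\end{equation}

\begin{lemma}\label{dominant}
Let $C$ be a compact subset of a chart. If $d$ is a sufficiently large multiple of $n$, then for all $y\in C$ and all $k$, the map $P^d_k(E_y)\lra\cB$ given by $E_d$ is a submersion outside a proper closed subvariety.
\end{lemma}

\begin{proof}
Fix $E$ and $k$. Every $\PGL_n$-bundle is trivial on $X\setminus\{x\}$ (\cite{DS}). So the neutral component of the affine Grassmannian at $x$, based at $E$, maps onto the component of $\cB$ that contains $E$.

The image of $P^d_k(E)$ in the affine Grassmannian is the Schubert variety of $d\varpi_k$, where $\varpi_k$ is the $k$-th fundamental coweight. All the coefficients of $\varpi_k$ on the simple coroots are positive. Hence, as $d$ runs over the multiples of $n$, these Schubert varieties increase and exhaust the neutral component. For large $d$, the image of $P^d_k(E)$ in $\cB^\circ$ therefore has positive measure. By Sard's theorem, the map is a submersion at some point, hence on a dense Zariski open set. This condition is open in $E$ and persists as $d$ increases, so we conclude by the compactness of $C$.
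\end{proof}

\subsection{Regularity of eigendistributions}

Let $d$ be as in Lemma \ref{dominant} for $C=C_0$, and let $b:W\lra Y_0$ be as above. Choose a transfer $S$ from $b^{-1}(C_0)$ to $C_0$ and put $T=S\circ b^*$. Then $T$ acts on the test sections supported in $C_0$, and
\begin{equation}\label{lift}
(A^d\psi)(\phi)=\psi(T\phi).
\end{equation}

\begin{proposition}\label{decomposition}
Let $\eps>0$ and $l_0\geq0$. Then $T=T'+R$, where $T'$ and $R$ take values in the sections supported in $C_0$, the operator $T'$ has a smooth compactly supported kernel, and
\begin{equation}\label{LY}
\|R\phi\|_0\leq\eps\|\phi\|_0,\qquad\|R\phi\|_l\leq\eps\|\phi\|_l+c\,\|\phi\|_{l-1}\quad(1\leq l\leq l_0)
\end{equation}
for some constant $c$. The transpose $R^t$ acts on $L^1(C_0)$ with norm at most $\eps$.
\end{proposition}

\begin{proof}
The tail of the series defining $S$ is as small as we wish in the $C^l$ operator norms for $l\leq l_0$, and we include it in $R$. What remains of $T$ has the form $\phi\mapsto a_*(\rho\cdot b^*\phi)$ on the manifold
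$$V=W\times_\cB Y_0=\{(y,\ E_y\supset\dots\supset E_d,\ E_d\simeq E_{y'},\ y')\}.$$
Here $b=y$ and $a=y'$ are submersions to $Y_0$, and $\rho\geq0$ is smooth with compact support in $a^{-1}(C_0)$.

Let $N\subset V$ be the closed set where $(a,b):V\lra Y_0\times Y_0$ is not a submersion. Equivalently, $N$ is the set where the restriction of $b$ to the fibers of $a$ is not a submersion. For $y'\in C_0$, we have
$$a^{-1}(y')=Y_0\times_\cB P^d_{n-k}(E_{y'}),$$
and the restriction of $b$ is the base change of $P^d_{n-k}(E_{y'})\lra\cB$. By Lemma \ref{dominant}, $N$ has measure zero in \emph{every} such fiber.

Let $N_\delta$ be the set of points of $\mathrm{supp}\,\rho$ at distance at most $\delta$ from $N$. The volume of $N_\delta\cap a^{-1}(y')$ is upper semi-continuous in $y'$ and decreases to $0$ with $\delta$. By Dini's theorem, its supremum $v(\delta)$ over $C_0$ tends to $0$.

Choose a smooth function $0\leq\theta\leq1$ which vanishes near $N$ and equals $1$ on $\mathrm{supp}\,\rho\setminus N_\delta$. Put $T'\phi=a_*(\theta\rho\cdot b^*\phi)$. Its kernel is the direct image of a smooth compactly supported section by the submersion $(a,b)$, so it is smooth.

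It remains to estimate $a_*((1-\theta)\rho\cdot b^*\phi)$. We differentiate at most $l$ times under the integral sign, using local product structures for $a$ chosen independently of $\delta$. The terms in which no derivative falls on $\theta$ are bounded by $c_\rho\,v(\delta)\|\phi\|_l$, where $c_\rho$ does not depend on $\delta$. The other terms involve at most $l-1$ derivatives of $\phi$. For small $\delta$, this gives \eqref{LY}.

Finally, $R$ is a sum of positive operators that integrate along submersions. So $R^t$ preserves absolute continuity, and the first estimate in \eqref{LY} bounds its norm on $L^1(C_0)$.
\end{proof}

\begin{corollary}\label{regularity}
The operator $A^d$ is compact on $\cL$. If $\psi\in\cD'$ and $A\psi=\beta\psi$ with $\beta\neq0$, then $\psi\in\cL$.
\end{corollary}

\begin{proof}
By Proposition \ref{decomposition}, $T^t$ is a norm limit of compact operators on $L^1(C_0)$. By \eqref{lift}, its restriction to $\cL$ is $A^d$. This proves the first statement.

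For the second, let $l_0$ be the order of $\psi$ near $C_0$. Put $\gamma=\beta^d$ and apply Proposition \ref{decomposition} with $\eps<|\gamma|$. For small $\kappa>0$, \eqref{LY} shows that $R$ has norm less than $|\gamma|$ with respect to $\sum_{l\leq l_0}\kappa^l\|\cdot\|_l$. Hence $\gamma^{-j}\psi(R^j\phi)\to0$ for every $\phi$ supported in $C_0$.

Since $T'$ has a smooth kernel, there is a smooth $u$ with $\psi(T'\phi)=\int u\phi$. By \eqref{lift},
$$\psi(\phi)=\gamma^{-1}\int u\phi+\gamma^{-1}\psi(R\phi).$$
Iterating, we find that $\psi(\phi)=\int v\phi$, where $v=\sum_{j\geq0}\gamma^{-j-1}(R^t)^ju$ converges in $L^1(C_0)$. On any other chart, with a transfer $S$ to $C_0$, we get $\psi(\phi)=\psi(S\phi)=\int(S^tv)\phi$. So $\psi\in\cL$.
\end{proof}

\subsection{A limit formula}

We will use Harish-Chandra's limit formula (\cite{HC}) for $\mathfrak{gl}_n(\C)$. It expresses the value at $0$ of a function $f\in C_c^\infty(\mathfrak{gl}_n(\C))$ as a limit of derivatives of its regular semisimple orbital integrals. We only need the following consequence.
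\begin{equation}\label{HC}
\parbox{0.85\textwidth}{If the direct image of the measure $f(M)\,dM$ by the characteristic polynomial is zero, then $f(0)=0$.}
\end{equation}

\begin{proof}[Proof of Part \emph{(1)} of Theorem \ref{analytic}]
Let $\psi\in\cD'$ be killed by all the $H_1(x)$. Fix a coordinate disc $U\subset X$ with center $x_0$. Let $Q$ be the manifold of subsheaves of $\cO_U^{\,n}$ whose quotient $\mathcal{T}$ has length $n$. The support map $Q\lra\Sym^nU$ is proper, and its fiber above $n$ distinct points is $(\mathbb{P}^{n-1})^n$.

A basis of $H^0(\mathcal{T})$ gives two matrices: the matrix $M$ of multiplication by the coordinate, and the matrix $v$ of the images of the $n$ generators. This identifies $Q$ with $\widehat{Q}/\GL_n$, where $\widehat{Q}$ is the open set of pairs $(M,v)$ such that the spectrum of $M$ lies in $U$ and the columns of $v$ generate $\C^n$ under $M$. The action is free, and the support map is the characteristic polynomial of $M$. The locus $M=0$ is a single orbit, which corresponds to $q_0=\cO_U^{\,n}(-x_0)$. We also see that $K_Q^{-1}\simeq(\det H^0(\mathcal{T}))^n$.

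Take a chart $Y$ through any given bundle, carrying a family of vector bundles trivialized over $U$. Each $q\in Q$ defines subsheaves $E_{y,q}\subset E_y$. We choose $Y$ to be versal for bundles with a level structure on the divisor $nx_0$. If $q$ is supported at $x_0$, then $\End(E_y)(-nx_0)$ is a subsheaf of $\End(E_{y,q})$ of full rank, and the induced map on $H^1$ is onto. So $y\mapsto E_{y,q}$ is a submersion to $\cB$. After shrinking $Y$ and $U$, this holds for all $q\in Q$.

The sequence $0\to E_{y,q}\to E_y\to\mathcal{T}\to0$ and Serre duality give
$$\omega_{E_y}\otimes\omega_{E_{y,q}}^{-1}\simeq\det\Hom(E_{y,q},\mathcal{T})\otimes\det\Hom(E_y,\mathcal{T}\otimes K)\simeq K_Q^{-2}.$$
So, for a test section $\phi$ on $Y$, the expression
$$\nu_\phi(q):=\int_Y\phi(y)\,\psi(E_{y,q})$$
is a density on $Q$. It is smooth, because $y\mapsto E_{y,q}$ is a submersion for each $q$.

Let $x_1,\dots,x_n\in U$ be distinct. On $Y\times(\mathbb{P}^{n-1})^n$, the isomorphism above differs from the product of the isomorphisms \eqref{hecke_iso} by an invertible holomorphic function, which can only depend on $y$. Since $H_1(x_1)\cdots H_1(x_n)\psi=0$, the integral of $\nu_\phi$ over this fiber is zero. Therefore the direct image of $\nu_\phi$ on $\Sym^nU$ is zero.

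Multiply $\nu_\phi$ by a cut-off function on $\Sym^nU$ equal to $1$ near $nx_0$. Lift the result to a compactly supported density on $\widehat{Q}$, using a non-negative density of mass $1$ along the $\GL_n$-orbits. Its direct image by the submersion $(M,v)\mapsto M$ is of the form $f(M)\,dM$ with $f\in C_c^\infty$, and $f(0)$ is a positive multiple of $\nu_\phi(q_0)$. By \eqref{HC}, $\nu_\phi(q_0)=0$. But $E_{y,q_0}=E_y(-x_0)$ and $E_y$ define the same $\PGL_n$-bundle. As $\phi$ is arbitrary, $\psi_Y=0$.
\end{proof}

\section{Galois-invariant opers and the spectrum}\label{galois}

\subsection{From real monodromy to distributions}\label{sheaves}

Let $\mathcal{D}_{\omega^{1/2}}$ be the sheaf of differential operators on $\omega^{1/2}$. For $\chi\in\Op$, consider the $D$-module
$$\Delta_\chi:=\omega^{-1/2}\otimes\big(\mathcal{D}_{\omega^{1/2}}\otimes_D\C_\chi\big)$$
on $\cB$. We use the following known results.

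\begin{enumerate}
\item[(a)] The module $\Delta_\chi$ is holonomic and is a Hecke eigensheaf with eigenvalue $V_\chi$ (\cite{BD}). It has regular singularities (\cite{AGKRRV}), and it is irreducible on each component of $\cB$ (\cite{FR}). See \cite[Theorem 1.12]{EFK2} for these statements.
\item[(b)] By the geometric Langlands theorem (\cite{GLC}), the category of Hecke eigensheaves with a given irreducible eigenvalue is equivalent to the category of complexes of vector spaces. In particular, two eigen-$D$-modules with this eigenvalue, each irreducible on every component, are isomorphic.
\item[(c)] Let $M$ and $M'$ be regular holonomic $D$-modules on a complex manifold $Y$, with associated perverse sheaves $\cP$ and $\cP'$. By a theorem of Kashiwara (\cite{Kashiwara}), the $\mathcal{D}_Y\otimes\ov{\mathcal{D}}_Y$-linear maps from $M\otimes\ov{M'}$ to the sheaf of distributions correspond bijectively to the morphisms $\ov{\cP'}\lra\mathbb{D}\cP$, where $\mathbb{D}$ is Verdier duality. This bijection is local and compatible with pullback by submersions.
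\end{enumerate}

\begin{proposition}\label{existence}
If $\chi$ is real, then $\cE_\chi$ is the direct sum of $n$ lines, one on each component of $\cB$.
\end{proposition}

\begin{proof}
By the definition of $\Delta_\chi$, a solution $\psi\in\cD'$ of \eqref{hitchin} is the same thing as a compatible family of pairings, one on each chart, from $\Delta_\chi\otimes\ov{\Delta_{\chi^*}}$ to distributions. The solution is the image of $1\otimes1$. Let $\cP_\chi$ be the perverse sheaf of $\Delta_\chi$. By (a) and (c),
$$\cE_\chi\simeq\Hom\big(\ov{\cP_{\chi^*}},\,\mathbb{D}\cP_\chi\big).$$
Complex conjugation and Verdier duality commute with the Hecke functors. So $\ov{\cP_{\chi^*}}$ and $\mathbb{D}\cP_\chi$ are Hecke eigensheaves, with eigenvalues $\ov{V_\chi^*}$ and $V_\chi^*$, and both are irreducible on each component. Since $\chi$ is real, these two irreducible eigenvalues are isomorphic. By the Riemann-Hilbert correspondence and (b), so are the two sheaves. Schur's lemma concludes the proof.
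\end{proof}

The next lemma is observed in \cite[\S1.3]{EFK2} for compactly supported half-densities. The same argument applies to $\cD'$.

\begin{lemma}\label{commute}
The Hecke operators commute with $D$ and $\ov{D}$ on $\cD'$. In particular, they preserve $\cE_\chi$.
\end{lemma}

\begin{proof}
Given $x$, pick $x'\neq x$, and let $\widehat{\cB}$ classify bundles with a formal trivialization at $x'$. The affine Lie algebra at $x'$ acts on the pullback of $\omega^{1/2}$ to $\widehat{\cB}$. Every element of $D$ is obtained by applying an element of the center of its vacuum module, at the critical level, to sections pulled back from $\cB$ (\cite{BD}).

The Hecke correspondence at $x$ lifts to $\widehat{\cB}$, and its two projections are equivariant for modifications at $x'$. The isomorphism \eqref{hecke_iso} is equivariant as well. Indeed, it is given by determinants of modules supported at $x$, whereas the action on $\omega$ is given by determinants of modules supported at $x'$. Pullback and integration over the compact fibers therefore commute with the affine Lie algebra and with its conjugate, hence with $D$ and $\ov{D}$.
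\end{proof}

\begin{proposition}\label{eigen}
Let $\chi$ be real. There is a point $x$ such that $H_1(x)$ has $n$ distinct non-zero eigenvalues on $\cE_\chi$. Moreover, $\cE_\chi\subset\cL$.
\end{proposition}

\begin{proof}
The $H_1(x)$ act on the finite-dimensional space $\cE_\chi$ and commute. If they were all nilpotent, they would have a common null vector, contrary to Part (1) of Theorem \ref{analytic}. So some $H_1(x)$ has an eigenvalue $\beta\neq0$. This operator permutes the $n$ lines of Proposition \ref{existence} cyclically, so its eigenvalues are the $n$ roots of $t^n=\beta^n$. By Corollary \ref{regularity}, the corresponding eigenvectors lie in $\cL$.
\end{proof}

\subsection{Square-integrability}

\begin{lemma}\label{w_finite}
The half-density $w$ of \eqref{def_w} belongs to $\cH$, and the Hecke operators are bounded on $\cH$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{eigen} to the uniformizing oper. It shows that each component carries a non-zero element of $\cL$, so $w$ is finite on a set of positive measure in each component.

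Suppose that $w=\infty$ on a set of positive measure in some component, and let $E\in\cB^\circ$ lie in that component. By Lemma \ref{dominant}, for some multiple $d$ of $n$, the submersive locus of $P^d_1(E)$ maps onto a dense Zariski open subset of the component. Hence $(H_1(x)^dw)(E)=\infty$. By \eqref{schur}, $w$ is then infinite almost everywhere on the component, which is a contradiction.

So $0<w<\infty$ almost everywhere. As $H_k(x)$ and $H_{n-k}(x)$ are transposes, \eqref{schur} and Schur's test show that they are bounded on $\cH$.

Now let $y\in C_0$ and $A=H_1(x)$. By Lemma \ref{dominant}, there is a chain of some length $d$ which starts at a point $E\in\cB^\circ$ and ends at $E_y$. Let $\phi\geq0$ be a test section on the chart $\cB^\circ$ with $\phi(E)>0$. The test section $b^*\phi$ of \eqref{def_A} is positive at a point above $E_y$. By \eqref{local}, $y$ has a neighborhood $O$ such that, for all $f\geq0$,
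$$\int_Of_{Y_0}\leq c\,f(b^*\phi)=c\int_{\cB^\circ}\phi\,A^df\leq c'\,\|f\|_\cH.$$
Covering $C_0$ by finitely many such sets, we get $\int wf\leq c''\|f\|_\cH$. Thus $w\in\cH$.
\end{proof}

\begin{proof}[Proof of Parts \emph{(2)} and \emph{(3)} of Theorem \ref{analytic}]
By Lemma \ref{w_finite}, $w^2$ is a finite measure on $\cB^\circ$. Division by $w$ identifies $\cL$ with $L^1(w^2)$ and $\cH$ with $L^2(w^2)$. In particular, $\cH\subset\cL\subset\cD'$.

By \eqref{schur}, $A=H_k(x)$ is bounded on $L^\infty(w^2)$. By Corollary \ref{regularity}, some power $B=A^d$ is compact on $L^1(w^2)$. Let $(\Pi_j)$ be conditional expectations with respect to finite partitions, converging strongly to the identity on $L^1$. Then $(1-\Pi_j)B$ tends to $0$ in norm on $L^1$ and stays bounded on $L^\infty$. By the Riesz-Thorin theorem, it tends to $0$ in norm on $L^2$. So $B$ is compact on $\cH$. The operator $A$ commutes with its adjoint $H_{n-k}(x)$, and a normal operator with a compact power is compact. This proves Part (3).

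Let $\psi\in\cD'$ satisfy $A\psi=\beta\psi$ with $\beta\neq0$, and put $\gamma=\beta^d$. By Corollary \ref{regularity}, $\psi$ lies in $L^1$. The Fredholm alternative, on $L^1$ and on $L^2$, gives
\begin{align*}
\dim\ker_{L^1}(B-\gamma)&=\dim\ker_{L^\infty}(B^t-\gamma)\\
&\leq\dim\ker_{L^2}(B^t-\gamma)=\dim\ker_{L^2}(B-\gamma).
\end{align*}
Since $L^2\subset L^1$, the two kernels of $B-\gamma$ coincide. Hence $\psi\in\cH$, which proves Part (2).
\end{proof}

\subsection{Proof of the correspondence}

\begin{proof}[Proof of Theorem \ref{main}]
The first statement is Proposition \ref{existence}. By Proposition \ref{eigen}, $\cE_\chi$ has a basis of eigenvectors of some $H_1(x)$, with distinct non-zero eigenvalues. These vectors lie in $\cH$, by Part (2) of Theorem \ref{analytic}. Every Hecke operator preserves $\cE_\chi$ by Lemma \ref{commute} and commutes with $H_1(x)$, so it is diagonal in the same basis.
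\end{proof}

\begin{proof}[Proof of Corollary \ref{ALC}]
Parts (1) and (3) of Theorem \ref{analytic} show that the hypothesis of Theorem \ref{EFK} holds. Let $\chi\in\Op_\R$. By Theorem \ref{main}, $\cE_\chi$ is spanned by joint eigenvectors in $\cH$, and each of them lies in $\cH_{\chi'}$ for some $\chi'\in\mathcal{S}$. Comparing the eigenvalues of $D$ on $\cB^\circ$, we find that $\chi'=\chi$. Thus $\mathcal{S}=\Op_\R$ and $\cE_\chi\subset\cH_\chi$. Both spaces have dimension $n$, so they are equal.
\end{proof}

\end{document}
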